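# A Chvátal–Erdős theorem for digraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every strongly $10^5a^3$-connected digraph with independence number at most $a$ has a directed Hamilton cycle. Whether any function of $a$ suffices was an open question, recorded in the surveys of Jackson and Ordaz (1990) and of Kühn and Osthus (2012). The cycle can be made to contain prescribed arcs. We also show that highly connected digraphs of bounded independence number are $k$-linked, by paths that cover all vertices.

## 1. Introduction

Digraphs are finite and have no loops or parallel arcs; 2-cycles are allowed. Paths and cycles are directed. We write $\kappa(D)\ge k$ if $D$ has more than $k$ vertices and remains strongly connected after deleting any fewer than $k$ of them. The *independence number* $\alpha(D)$ is the largest size of a vertex set spanning no arc.

Chvátal and Erdős [6] proved that a graph on at least three vertices is Hamiltonian if its connectivity is at least its independence number. The directed version is the following question, discussed by Jackson and Ordaz [12] and stated as Question 9 by Kühn and Osthus [14].

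> Is there a function $f_0$ such that every digraph $D$ with $\alpha(D)\le a$ and $\kappa(D)\ge f_0(a)$ has a Hamilton cycle?

It is still listed as open in the 2026 paper [20]. We write $f_0(a)$ for the least such value.

### Previous results

Camion's theorem [4] gives $f_0(1)=1$. To my knowledge, even the finiteness of $f_0(2)$ was unknown. Several weaker conclusions were known:

- If $\kappa(D)\ge\alpha(D)$, then $D$ has a *cycle factor*, that is, a spanning union of disjoint cycles (see [1, 12]).
- A strongly connected digraph with $\alpha\le2$ has a Hamilton path (Chen and Manalastas [5]).
- A nontrivial strongly connected digraph is covered by $\alpha$ cycles, not necessarily disjoint (Bessy and Thomassé [3]).

Hamiltonicity was known under a much stronger hypothesis. Let $\alpha_2(D)$ be the largest size of a set spanning no *2-cycle*, and define $f_2$ accordingly. Jackson [10] proved $f_2(a)\le 2^a(a+2)!$. Ai and Shi [1] improved this to $O(a^2)$, and Li and Ning [15] to $O(a\log^4a/(\log\log a)^2)$. These results say nothing about oriented graphs, for which $\alpha_2$ equals the number of vertices. Kühn and Osthus [14] remark that it is unclear whether oriented graphs admit any Chvátal–Erdős theorem.

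### New results

A *linear forest* is a union of vertex-disjoint paths.

**Theorem 1.** *Let $D$ be a digraph with $\alpha(D)\le a$, and let $L\subseteq D$ be a linear forest with $\ell\ge0$ arcs. If*
$$\kappa(D)\ge 10^5a^3+30\ell,$$
*then $D$ has a Hamilton cycle containing $L$. In particular, $f_0(a)\le10^5a^3$.*

This answers the question and applies to oriented graphs. The complete bipartite digraph with parts of sizes $a-1$ and $a$ gives $f_0(a)\ge a$. We do not determine the order of growth of $f_0$, and we do not improve the bound of [15] on $f_2$.

Thomassen proved that highly connected tournaments are $k$-linked [18], and that no connectivity forces a general digraph to be even 2-linked [19]. We show that bounded independence number is enough.

**Theorem 2.** *For all $a,k\ge1$ there is $g(a,k)$ with the following property. If $\alpha(D)\le a$, $\kappa(D)\ge g(a,k)$, and $s_1,t_1,\dots,s_k,t_k$ are distinct vertices, then $V(D)$ can be partitioned into paths $P_1,\dots,P_k$, where $P_i$ goes from $s_i$ to $t_i$.*

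### Method

The plan comes from the work of Gishboliner, Krivelevich and Michaeli [9] on oriented discrepancy. They plant small gadgets ("good diamonds") that can be traversed in two ways. They force one traversal of each into a Hamilton cycle, using an extension lemma that gives no control over directions. Only afterwards do they flip the gadgets that came out wrongly.

We also plant, extend and flip. Our extension step gives no control over the number of cycles, and flipping one of our gadgets merges two cycles. Section 3 constructs a small system of gadgets that repairs every cycle factor containing it, provided that each cycle meets the system. Sections 4–7 produce such a factor. As in the second half of [9], the absence of large independent sets supplies a cover by few paths, which is completed through reserved sets.

Some ingredients come from elsewhere. Forcing connecting arcs into a cycle factor is used for $\alpha_2$ in [1, 10]. Small sets that dominate all but few vertices, where "few" is measured against degrees, are used for tournaments by Kühn, Lapinskas, Osthus and Patel [13] and by Pokrovskiy [16]. We also use absorption, multiplicative weights and Pósa-type rotations.

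## 2. Preliminaries

**Throughout, $D$ is a digraph with $\alpha(D)\le a$.** A single vertex counts as a path. The first and last vertices of a path are its *start* and *end*. All in- and out-degrees are at least $\kappa(D)$, and $\kappa(D-U)\ge\kappa(D)-|U|$. Every statement has a *dual*, obtained by reversing all arcs.

We need a known strong form of the Gallai–Milgram theorem [8] (see [2]).

**Lemma 3.** *Every family $\mathcal P$ of disjoint paths can be replaced by at most $a$ disjoint paths covering the same vertices, whose starts are starts of $\mathcal P$ and whose ends are ends of $\mathcal P$.*

*Proof.* We show that if $|\mathcal P|>a$, then there is such a replacement with exactly $|\mathcal P|-1$ paths. Use induction on the number of covered vertices. There is an arc $uv$ between two ends. If $v$ is a one-vertex path, append it to $u$.

Otherwise delete $v$, so that its predecessor $v^-$ becomes an end, and apply induction. Exactly one end is lost, so $v^-$ or $u$ is still an end. Append $v$ to $v^-$ if $v^-$ is an end, and to $u$ otherwise. ∎

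We will also use the following fact.

$$\text{In any vertex set } N,\text{ all but at most }5a\text{ vertices have at least three out-neighbours in }N. \tag{1}$$

Indeed, the exceptions induce a digraph with out-degrees at most 2. Its underlying graph is 4-degenerate, hence 5-colourable.

A *link* between distinct vertices $x,x'$ is a set of four further vertices $y,w,z,z'$ such that, after possibly exchanging $x$ and $x'$, the digraph contains the arcs
$$xy,\qquad xw,\ yw,\qquad yz,\ yz',\ x'z,\ x'z'.$$

**Lemma 4.** *Let $x_1,\dots,x_{2a}$ be distinct vertices, and let $N_i\subseteq N^+(x_i)\setminus\{x_1,\dots,x_{2a}\}$ with $|N_i|\ge9a$. Then for some $i\ne j$ there is a link between $x_i$ and $x_j$ contained in $N_i\cup N_j$.*

*Proof.* By (1), choose $N_i'\subseteq N_i$ of size $4a$ whose vertices each have at least three out-neighbours in $N_i$. Suppose some $y\in N_i'$ has two out-neighbours $z,z'\in N_j$, where $j\ne i$. Then an out-neighbour $w\in N_i\setminus\{z,z'\}$ of $y$ completes a link.

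Otherwise the sets $N_i'$ are pairwise disjoint, and each of their vertices has at most one out-neighbour in each other set. Choose one vertex from each $N_i'$ uniformly and independently. The expected number of arcs spanned is at most $2a(2a-1)/(4a)<a$. So some choice spans fewer than $a$ arcs and contains an independent set of size $a+1$, a contradiction. ∎

Call $x,x'$ *$t$-out-close* if, for every set $U$ of at most $t$ vertices, some link between them is disjoint from $U$. Here $U$ may contain $x$ and $x'$. The dual notion is *$t$-in-close*.

**Lemma 5.** *Suppose that all out-degrees are at least $2at+11a$. Then every $Q\subseteq V(D)$ has a subset $I$ with $|I|<2a$ such that each vertex of $Q\setminus I$ is $t$-out-close to a vertex of $I$.*

*Proof.* Take a maximal $I\subseteq Q$ containing no $t$-out-close pair. Suppose it contains distinct vertices $x_1,\dots,x_{2a}$. For $i\ne j$, choose a set $U_{ij}=U_{ji}$ of at most $t$ vertices meeting every link between $x_i$ and $x_j$. Obtain $N_i$ from $N^+(x_i)$ by deleting $x_1,\dots,x_{2a}$ and $\bigcup_{j\ne i}U_{ij}$. Then $|N_i|\ge9a$. Lemma 4 gives a link between some $x_i,x_j$ that avoids $U_{ij}$, a contradiction. ∎

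## 3. Connectors

A *switch* in a linear forest $F$ is a pair of arcs $uv,u'v'$ on different paths of $F$ such that $uv'$ and $u'v$ are arcs of $D$. To *flip* it is to replace $uv,u'v'$ by $uv',u'v$.

Suppose $F$ is equipped with a family of pairwise arc-disjoint switches. Form a graph on the paths of $F$ with one edge for each switch, and call its components *classes*. If there is just one class, $F$ is a *connector*.

**Lemma 6.** *Suppose that a cycle factor $M$ contains a connector $F$, and that every cycle of $M$ meets $V(F)$. Then $D$ has a Hamilton cycle containing all arcs of $M$ that are not in $F$.*

*Proof.* Flipping a switch whose arcs lie on different cycles merges those cycles. We perform only such flips. Thus the vertices of each path of $F$ always lie on one cycle, and each cycle always meets $V(F)$.

While there are at least two cycles, some switch has its two paths on different cycles, because there is only one class. This switch has not been flipped before. By arc-disjointness both its arcs are still present, so we can flip it. ∎

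**Lemma 7.** *Let $S,T$ be disjoint vertex sets with $|S|+|T|=s\ge2$, and suppose $\kappa(D)\ge4s+411a^3$. Then there is a connector with at most $4s+200a^2$ vertices in which each vertex of $S$ is a start, each vertex of $T$ is an end, and no path contains two vertices of $S\cup T$.*

*Proof.* We grow a linear forest with switches, by adding new paths and prolonging existing ones. Two paths are never concatenated. Vertices outside the current forest are *fresh*. We use at most $4s+200a^2$ vertices in total. Hence every vertex always has at least $9a$ fresh in-neighbours and $9a$ fresh out-neighbours, and the fresh vertices induce a strongly connected digraph.

Suppose $x,x'$ are ends of different paths and $y,w,z,z'$ is a fresh link between them. We can *join* these ends by adding the arcs $xy,yz,x'z'$ and recording the switch $\{yz,x'z'\}$. This uses three fresh vertices and puts the two paths in the same class. Starts are joined dually.

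Given $m$ paths of the forest, we can *reduce them at their ends*. As long as they meet at least $2a$ classes, Lemma 4 lets us join the ends of two of them in different classes. After using at most $3m$ vertices, they meet fewer than $2a$ classes. Reduction at the starts is dual.

**Step 1.** Begin with the vertices of $S\cup T$ as one-vertex paths. Reduce the paths of $S$ at their ends, and those of $T$ at their starts. The forest now has at most $4s$ vertices. Let $D_1$ be the digraph induced by the other vertices, and put $t=200a^2$. All in- and out-degrees in $D_1$ are at least $411a^3\ge2at+11a$. From now on, closeness refers to $D_1$ and this value of $t$.

**Step 2.** Apply Lemma 5 in $D_1$ a total of $8a$ times, each time to the set of vertices not yet selected. Let $A$ be the union of the selected sets. Continue with $8a$ applications of the dual lemma, obtaining a set $B$ disjoint from $A$. Then $|A|,|B|\le16a^2$. Every other vertex of $D_1$ is out-close to at least $8a$ vertices of $A$ and in-close to at least $8a$ vertices of $B$.

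Add the vertices of $A\cup B$ as one-vertex paths. Reduce the paths of $A$ at their *starts*, and those of $B$ at their *ends*. All vertices of $A$ are still ends, and all vertices of $B$ are still starts. There are fewer than $8a$ classes, and at most $128a^2$ vertices of $D_1$ have been used.

**Step 3.** We merge the remaining classes in rounds. Each round decreases the number of classes and uses at most eight vertices. In each round, at most one vertex of $A$ ceases to be an end, and at most one vertex of $B$ ceases to be a start. Between rounds, every class meets $S\cup T\cup A\cup B$, and no path contains two vertices of this set.

There are fewer than $8a$ rounds, so at most $128a^2+64a\le t$ vertices of $D_1$ are ever used. Thus close pairs always have fresh links. At the beginning of a round, choose for each fresh vertex $u$:

- a vertex $\varphi(u)\in A$ that is out-close to $u$ and is still an end;
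- a vertex $\psi(u)\in B$ that is in-close to $u$ and is still a start.

*Case 1: there is a path on one or two fresh vertices, with start $u$ and end $v$, such that $\psi(u)$ and $\varphi(v)$ lie in different classes.* Add this path. Join the ends $v,\varphi(v)$, and then the starts $u,\psi(u)$. This merges the two classes using at most eight vertices.

*Case 2: there is no such path.* Since the fresh vertices induce a strongly connected digraph, all the vertices $\varphi(u)$ and $\psi(u)$ lie in one class $\mathcal C$. Take another class $\mathcal C'$. Suppose it has a path containing a vertex of $S\cup B$; the case of $T\cup A$ is dual. The end $x$ of this path is not in $T\cup A$.

By (1), $x$ has distinct fresh out-neighbours $u,z,z'$ such that $uz$ and $uz'$ are arcs. Add the arc $xz$ and the new path $uz'$, and record the switch $\{xz,uz'\}$. Then join the starts $u,\psi(u)$. This merges $\mathcal C'$ with $\mathcal C$ using six vertices.

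Every switch consists of newly added arcs, so the switches are arc-disjoint. The vertices of $S$ remain starts and those of $T$ remain ends throughout. When one class remains, we have the required connector. ∎

## 4. Flexible matchings

**Lemma 8.** *Suppose $\kappa(D)\ge151a^2$, and let $Z$ be a nonempty set of at most $5a+1$ vertices. There are disjoint sets $X\supseteq Z$ and $Y$, with $|X|+|Y|\le70a$, such that for every $x\in X$ there is a perfect matching of arcs from $X\setminus\{x\}$ to $Y$.*

*Proof.* It suffices to find a tree on $X\cup Y$ whose edges are arcs from $X$ to $Y$, and in which each vertex of $Y$ has degree two. Indeed, we can then root the tree at $x$ and match each vertex of $Y$ with its unique child.

Apply Lemma 5 with $t=70a$ and $Q=V(D)$ to obtain $I$. Begin with the edgeless forest on $X=Z\cup I$, with $Y=\varnothing$. It has at most $7a$ vertices. We repeatedly merge two components using at most nine new vertices, so at most $70a$ vertices are ever used.

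Suppose there are at least two components, and let $R$ be the set of unused vertices. Each $u\in R$ is $t$-out-close to some $\varphi(u)\in I$. We can *attach* $u$ to the component of $\varphi(u)$ as follows. Take a link $y,w,z,z'$ for the pair $\{x,x'\}=\{u,\varphi(u)\}$ that avoids all used or reserved vertices. Add $u,y$ to $X$, add $w,z$ to $Y$, and add the edges $xw,yw,yz,x'z$.

Label each $u\in R$ by the component of $\varphi(u)$, and each vertex of $X$ by its own component. We claim that some $v\in R$ has two in-neighbours $u,u'\in X\cup R$ with different labels. Note that $\kappa(D[R])>2a$.

If all of $R$ has one label, take $u\in X$ with another label. Choose an out-neighbour $v\in R$ of $u$, and an in-neighbour $u'\in R$ of $v$.

Otherwise, partition $R$ into nonempty sets $R_1,R_2$ sharing no label, with $|R_2|>a$. Let $N$ be the set of vertices of $R_2$ with an in-neighbour in $R_1$. Either $N=R_2$, or $D[R]-N$ is not strongly connected. In both cases $|N|>a$, so $N$ spans an arc $u'v$. Since $v$ also has an in-neighbour $u\in R_1$, the claim follows.

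Reserve $u,u',v$, and attach those of $u,u'$ that lie in $R$. Add $v$ to $Y$, with edges $uv,u'v$. This merges two components using at most nine new vertices. ∎

## 5. Almost dominating sets

A digraph of bounded independence number need not have a dominating set of bounded size. The next lemma provides a substitute, in which the exceptional vertices occupy few levels and are few compared with their degrees. From now on, put
$$p=8a^2.$$

**Lemma 9.** *Suppose all out-degrees are positive, and let $W\subseteq V(D)$. There are disjoint sets $Z_1,\dots,Z_{3p}\subseteq V(D)\setminus W$, each of size at most $5a$, and a function $\rho:V(D)\to\{1,2,\dots\}\cup\{\infty\}$ such that:*

1. *$\rho$ takes at most $3a$ finite values, and $\rho(v)\le d^+(v)$ whenever $\rho(v)$ is finite;*
2. *for every positive integer $d$, at most $d/12$ vertices satisfy $\rho(v)\le d$;*
3. *every $v\notin W\cup\bigcup_iZ_i$ with $\rho(v)=\infty$ has an out-neighbour in more than $2p$ of the sets $Z_i$.*

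*Proof.* **First stage.** Order $V(D)\setminus W$ by nondecreasing out-degree in $D$. For $i=1,\dots,3p$, construct an independent set $I_i$ greedily in this order, among the vertices outside $I_1\cup\dots\cup I_{i-1}$. Let $I=\bigcup_iI_i$, and list its vertices in order as $z_1,z_2,\dots$. Then $|I|\le3pa$, and each $v\notin W\cup I$ is adjacent to an earlier vertex in every $I_i$.

Call $v\notin W\cup I$ *suspect* if at least $p$ of the sets $I_i$ contain no out-neighbour of $v$. A suspect vertex $v$ has at least $p$ earlier in-neighbours in $I$. Suppose exactly $h$ vertices of $I$ precede $v$, and put
$$j=\lfloor h/p\rfloor\in\{1,\dots,3a\},\qquad r(v)=d^+(z_{jp})\le d^+(v).$$
Since $h-jp<p$, one of $z_1,\dots,z_{jp}$ is an in-neighbour of $v$. Hence at most $jp\cdot d^+(z_{jp})$ suspect vertices have a given value of $j$. It follows that
$$\sum_{v\text{ suspect}}\frac1{r(v)}\le\sum_{j=1}^{3a}jp\le9a^2p. \tag{2}$$

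**Second stage.** Say that a set $J$ *covers* $v$ if $v\in J$ or $v$ has an out-neighbour in $J$. For any positive weights $\mu$ on a set $Q$, some independent $J\subseteq Q$ covers at least half of the weight. To see this standard fact, note that
$$\sum_{v\in Q}\mu(v)\bigl(\mu(N^-(v)\cap Q)-\mu(N^+(v)\cap Q)\bigr)=0.$$
Choose $v$ for which the bracket is nonnegative. Put it in $J$, delete it and all its neighbours from $Q$, and repeat. At each step, $v$ covers at least half of the deleted weight.

Applying this fact four times, each time to the vertices not yet covered, gives a set of at most $4a$ vertices covering all but at most $1/16$ of the weight.

Give each suspect vertex $v$ the initial weight $1/r(v)$. For $i=1,\dots,3p$, choose such a set $J_i$ among the remaining suspect vertices, using the current weights. Remove $J_i$, and multiply by 8 the weight of every remaining suspect vertex not covered by $J_i$. Each step multiplies the total weight by at most $1+7/16<3/2$.

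Put $Z_i=I_i\cup J_i$. Call $v\notin W\cup\bigcup_iZ_i$ *bad* if at least $p$ of the sets $Z_i$ contain no out-neighbour of $v$. A bad vertex is suspect, and its final weight is at least $8^p/r(v)=2^{3p}/r(v)$. By (2),
$$\sum_{v\text{ bad}}\frac1{r(v)}\le9a^2p\left(\frac34\right)^{3p}=72a^4\left(\frac34\right)^{24a^2}<\frac1{12}.$$
Set $\rho(v)=r(v)$ for bad $v$, and $\rho(v)=\infty$ otherwise. Properties 1 and 3 hold by construction, and property 2 follows from the last inequality. ∎

## 6. The extension lemma

**Lemma 10.** *Let $K\subseteq D$ be a subdigraph without isolated vertices, with all in- and out-degrees at most one, and suppose $\kappa(D)>6|V(K)|$. Let $\rho^+$ satisfy properties 1 and 2 of Lemma 9, and let $\rho^-$ satisfy their duals. Then $K$ is contained in a spanning disjoint union $M$ of paths and cycles such that:*

- *every cycle of $M$ meets $V(K)$;*
- *$M$ has at most $7a^2$ paths;*
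- *the start $u$ and end $v$ of each path lie outside $V(K)$ and satisfy $\rho^-(u)=\rho^+(v)=\infty$.*

*Proof.* Call a spanning disjoint union of paths and cycles *admissible* if it contains $K$, all its cycles meet $V(K)$, and none of its paths starts or ends in $V(K)$.

We first find an admissible $M$ with at most $a$ paths. The starts and the ends of the path components of $K$ form disjoint sets of equal size. Delete all other vertices of $K$ from $D$. By Menger's theorem, there are disjoint paths from all these ends to all these starts, with some pairing. Together with $K$ they form disjoint cycles, each meeting $V(K)$. Cover the remaining vertices by at most $a$ disjoint paths, using Lemma 3.

A path from $u$ to $v$ carries two *tokens*, of values $\rho^-(u)$ and $\rho^+(v)$. At most $6a$ finite values are possible. Since $a+6a\cdot a\le7a^2$, it suffices to prove the following claim and apply it to these values in increasing order.

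**Claim.** *Let $d$ be finite. If $M$ is admissible, has $m$ paths, and has all token values at least $d$, then there is an admissible $M'$ with at most $m+a$ paths and all token values greater than $d$.*

Call a path *free* if it avoids $V(K)$. Call it *active* if it is not free or carries a token of value $d$. We remove the tokens of value $d$ one at a time, without increasing the number of active paths.

Suppose a path $P$ has end $v$ with $\rho^+(v)=d$; the case of a start is dual. Let
$$E=V(K)\cup\{x:\rho^+(x)\le d\}\cup\{x:\rho^-(x)\le d\}.$$
We have $d^+(v)\ge d$ and $d^+(v)>6|V(K)|$, so
$$3|E|\le3|V(K)|+d/2<d^+(v).$$
Thus $v$ has an out-neighbour $w$ such that none of $w,w^-,w^+$ lies in $E$. Here $w^-$ and $w^+$ are the predecessor and successor of $w$ in the current $M$, where they exist.

Delete the arc $w^-w$, if it exists, and add $vw$. If this creates a cycle avoiding $V(K)$, also delete $ww^+$. No arc of $K$ is deleted, since $w\notin V(K)$. The vertex $v$ is no longer an end. New tokens occur only at $w^-,w,w^+$, so they lie outside $V(K)$ and have values greater than $d$. In particular, the result is admissible.

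The path $P$ was active. In each of the three possible cases, the number of active paths does not increase.

- *$w$ lay on a cycle.* Then $P$ and this cycle become one path.
- *$w$ lay on another path $P'$.* Then $P$ is prolonged by the part of $P'$ from $w$ onwards. The part of $P'$ before $w$, if any, remains a path, and it is inactive if $P'$ was inactive.
- *$w$ lay on $P$.* Then $P$ is replaced by its part before $w$, if any, together with either a cycle meeting $V(K)$ or an inactive path from $w^+$ to $w$.

When no token of value $d$ remains, there are therefore at most $m$ paths that are not free. Apply Lemma 3 to the free paths. It replaces them by at most $a$ paths and creates no new tokens. This proves the claim and the lemma. ∎

## 7. Proof of Theorem 1

We may assume that $L$ has no one-vertex paths, so $|V(L)|\le2\ell$.

**Planting absorbers.** Apply Lemma 9 with $W=V(L)$, obtaining sets $Z_i^+$ and a function $\rho^+$. Apply its dual with $W=V(L)\cup\bigcup_iZ_i^+$, obtaining sets $Z_i^-$ and a function $\rho^-$. Greedily choose $3p$ vertex-disjoint arcs $x_iy_i$ avoiding $L$ and all these sets.

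For each $i\le3p$, apply Lemma 8 to $Z_i^-\cup\{x_i\}$, and its dual to $Z_i^+\cup\{y_i\}$. Before each application, delete $V(L)$ and all other vertices chosen so far. At most $2\ell+3p\cdot140a=2\ell+3360a^3$ vertices are deleted, so the connectivity hypothesis holds. We obtain pairwise disjoint sets
$$X_i\supseteq Z_i^-\cup\{x_i\},\qquad Y_i',\qquad X_i',\qquad Y_i\supseteq Z_i^+\cup\{y_i\}.$$
For all $x\in X_i$ and $y\in Y_i$, there are perfect matchings of arcs from $X_i\setminus\{x\}$ to $Y_i'$ and from $X_i'$ to $Y_i\setminus\{y\}$. Write $M_i(x,y)$ for their union. Then
$$G_i=M_i(x_i,y_i)\cup\{x_iy_i\}$$
is a perfect matching from $X_i\cup X_i'$ to $Y_i\cup Y_i'$. Put $X=\bigcup_i(X_i\cup X_i')$ and $Y=\bigcup_i(Y_i\cup Y_i')$, so that $|X|+|Y|\le3360a^3$.

**Planting a connector.** Delete the $\ell$ vertices of $L$ that are not ends. In the remaining digraph apply Lemma 7 with
$$T=X,\qquad S=Y\cup\{\text{ends of the paths of }L\}.$$
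Here $s\le3360a^3+\ell$, so the connectivity hypothesis holds. Let $F$ be the resulting connector, and put
$$K=L\cup F\cup\bigcup_iG_i.$$
By the choice of $S$ and $T$, all in- and out-degrees in $K$ are at most one, and $L$, $F$ and the $G_i$ are arc-disjoint. Since $F$ has at least two paths, each of them contains an arc of a switch. Thus $K$ has no isolated vertices. Finally,
$$|V(K)|\le\ell+4s+200a^2\le13640a^3+5\ell<\kappa(D)/6.$$

**Extending.** Apply Lemma 10 to $K,\rho^+,\rho^-$ in $D$, obtaining $M$. Consider a path of $M$, from $u$ to $v$. Its endpoints avoid $V(K)$, which contains $V(L)$ and all the sets $Z_i^\pm$. By property 3 of Lemma 9, $u$ has an in-neighbour $x\in Z_i^-$ for more than $2p$ indices $i$. Likewise, $v$ has an out-neighbour $y\in Z_i^+$ for more than $2p$ indices. So more than $p$ of the $3p$ indices have both properties.

There are at most $7a^2<p$ paths, so we can assign distinct such indices to them. For each path, with its index $i$ and neighbours $x,y$, replace $G_i$ by
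$$M_i(x,y)\cup\{xu,vy\}.$$
Every vertex now has in- and out-degree one. We have obtained a cycle factor $M^*$ containing $L\cup F$.

**Flipping.** Each cycle of $M^*$ either is a cycle of $M$ or contains a new arc, and every new arc meets $X\cup Y$. So each cycle meets $V(K)=V(L)\cup V(F)$. A cycle meeting $L$ contains a whole path of $L$, whose end lies in $F$. Hence every cycle of $M^*$ meets $V(F)$. By Lemma 6, $D$ has a Hamilton cycle containing $L$. ∎

## 8. Proof of Theorem 2

Add the arcs $t_is_{i+1}$, with indices modulo $k$, if they are not present. This neither increases $\alpha$ nor decreases $\kappa$. It suffices to find a Hamilton cycle through these arcs in their natural cyclic order, since deleting them then leaves the required paths.

For $k\le2$ the order is automatic, so Theorem 1 shows that $g(a,k)=10^5a^3+30k$ works. For larger $k$ we use two published facts about directed multigraphs. Write $\lambda(x,y)$ for the maximum number of arc-disjoint paths from $x$ to $y$.

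- **Splitting off** (Frank [7], Jackson [11]). Let $v$ be a vertex of an Eulerian directed multigraph, with loops discarded. The arcs entering $v$ can be paired with those leaving $v$, and each pair $uv,vw$ replaced by $uw$, without changing $\lambda(x,y)$ for any distinct $x,y\ne v$.
- **Weak linkage** (Shiloach [17], from Edmonds' branching theorem; see [2]). If $\lambda(x,y)\ge k$ for all distinct $x,y$, then any $k$ ordered pairs of vertices can be joined by arc-disjoint paths.

**Planting and extending.** A *hub* consists of two disjoint sets of $4k+1$ vertices, together with all arcs from the first to the second. By Turán's theorem, any $n\ge2a$ vertices of $D$ span at least $n^2/(4a)$ arcs. By the Kővári–Sós–Turán theorem, every vertex set that is large enough in terms of $a$ and $k$ therefore contains a hub.

Taking $g(a,k)$ large, choose disjoint hubs $H_i\subseteq N^+(s_i)$ and $H_i'\subseteq N^-(t_i)$, for $i\le k$, avoiding all the prescribed vertices. In each hub fix a perfect matching, with arcs numbered $0,\dots,4k$. Let $Q_i$ be the path that follows arc $0$ of $H_i'$, then visits $t_i$ and $s_{i+1}$, and then follows arc $0$ of $H_{i+1}$.

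For $j=1,\dots,4k$, apply Lemma 7 with $T=\varnothing$ and with $S$ the set of heads of the $2k$ arcs numbered $j$, after deleting all other vertices chosen so far. Call the resulting connector $F_j$. The hub matchings, the paths $Q_i$ and the connectors $F_j$ together form a linear forest of size bounded in terms of $a$ and $k$. By Theorem 1 it lies in a Hamilton cycle $C$.

**Reordering.** A *junction* is a hub matching or a switch of some $F_j$. Junctions are disjoint sets of arcs of $C$. Within each junction, $D$ contains every arc from a tail to a head. Deleting all junction arcs cuts $C$ into paths, which we call *segments*.

Define a directed multigraph $\mathcal E$ whose vertices are the junctions. It has one arc for each segment, going from the junction just before the segment to the junction just after it. The cycle $C$ gives an Euler tour of $\mathcal E$. Conversely, every Euler tour gives a Hamilton cycle of $D$ that traverses the segments in the corresponding order. The segment containing $t_is_{i+1}$ is an arc $e_i$ from $H_i'$ to $H_{i+1}$.

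Since $F_j$ is a connector, any two hubs are joined in the underlying graph of $\mathcal E$ using only segments contained in $F_j$. Thus every cut separating two hubs is crossed by at least $4k$ arcs. As $\mathcal E$ is Eulerian, at least $2k$ cross in each direction. So $\lambda\ge2k$ between any two hubs.

Split off all vertices other than the hubs. The arcs of the resulting multigraph represent arc-disjoint trails of $\mathcal E$, and they include $e_1,\dots,e_k$. After deleting these $k$ arcs, we still have $\lambda\ge k$ between all pairs. By weak linkage, $\mathcal E-\{e_1,\dots,e_k\}$ contains arc-disjoint trails $R_i$ from $H_i$ to $H_i'$.

The closed trail $R_1e_1R_2e_2\cdots R_ke_k$ extends to an Euler tour of $\mathcal E$ by repeatedly inserting closed trails of unused arcs. This preserves the cyclic order of $e_1,\dots,e_k$. The corresponding Hamilton cycle is the one required. ∎
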